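# Random hyperbolic surfaces with many boundaries & the Brownian surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Weil–Petersson random hyperbolic surfaces of fixed genus $g$ having one cusp, a large number $n$ of further cusps or short geodesic boundaries, and finitely many boundaries of length $O(\sqrt n)$. When distances are divided by $n^{1/4}$, these surfaces converge in the Gromov–Hausdorff–Prokhorov sense to the Brownian surfaces of Bettinelli and Miermont, with explicit scaling constants. Every compact orientable Brownian surface arises in this way. The case of the sphere with cusps only is due to Budd and Curien. The proof encodes a surface by a one-face map with real labels, on which the Weil–Petersson measure becomes a Lebesgue measure.

## 1. Introduction

**Weil–Petersson random surfaces.** Let $\mathcal M_{g,N}(\mathbf L)$ be the moduli space of hyperbolic surfaces of genus $g$ with $N$ labeled geodesic boundaries of lengths $\mathbf L$, where length $0$ means a cusp. It carries the finite Weil–Petersson measure $\mathrm{WP}$. Following Mirzakhani [Mir], most work on the resulting random surfaces concerns large genus. Here $g$ is fixed and $N$ grows.

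Budd and Curien [BC] proved that the random sphere with $n+1$ cusps, rescaled by $n^{-1/4}$, converges to the Brownian sphere. Their local limit has since been shown to be parabolic and to rescale to the Brownian plane [W+]. Their tree encoding was extended to spheres with geodesic boundaries by Budd, Meeusen and Zonneveld [BMZ] and by Zonneveld [Zon]. To our knowledge, no compact scaling limit of this kind was known in positive genus or in the presence of geodesic boundaries. In positive genus the angle coordinates of [BC] satisfy $2g$ nonlinear constraints, an obstacle noted in that paper.

**Random maps.** Le Gall [LG] and Miermont [Mie] obtained the Brownian sphere as the limit of planar quadrangulations. Bettinelli and Miermont [BM], building on [Bet], treated all compact orientable topologies. Their limit is the **Brownian surface** $\mathbf S^{[g]}_{\boldsymbol\ell}$ of genus $g$, unit area and boundary lengths $\boldsymbol\ell=(\ell_1,\dots,\ell_b)\in[0,\infty)^b$. A boundary of length $0$ is a marked point.

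**Main result.** Fix $g,b\ge0$ and a probability measure $\nu$ on $\{0\}\cup[A^{-1},A]$ for some $A\ge 1$. Given $\mathbf L^n=(L^n_1,\dots,L^n_b)\in(0,\infty)^b$, let $\mathcal S_n$ be sampled from the normalized version of
$$\nu^{\otimes n}(\mathrm d\mathbf L')\,\mathrm{WP}\quad\text{on }\mathcal M_{g,1+b+n}(0,\mathbf L^n,\mathbf L').$$
The first cusp is the **origin**, the next $b$ boundaries are **prescribed**, and the last $n$ are **ordinary**. For $\nu=\delta_L$ this is the Weil–Petersson surface whose ordinary boundaries all have length $L$.

Let $\mathcal S_n^\circ$ be the complement of the cusp neighborhoods bounded by horocycles of length $1$. Let $\mu_n$ and $\mu_n^\circ$ be the normalized area measures of $\mathcal S_n$ and $\mathcal S_n^\circ$. In terms of Bessel functions, put
$$G_\theta(z)=\frac{\sqrt z}{\theta}J_1(2\theta\sqrt z),\qquad \Theta(z)=\int I_0(L\sqrt z)\,\nu(\mathrm dL),\qquad \Psi=\log\frac{\Theta}{G_\pi}.$$
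With $c_0$ the first zero of $J_0$, the function $\Psi$ has a unique critical point $R$ in $(0,(c_0/2\pi)^2]$. Set
$$\zeta=\Psi''(R)^{-1/2},\qquad c_\nu=\sqrt{2/(3\zeta)}.$$

**Theorem 1 (Scaling limit in every topology).** *Assume that for each $i\le b$,*
$$\frac{\zeta}{2\sqrt R}\,\frac{L_i^n}{\sqrt n}\longrightarrow\ell_i\in[0,\infty)\qquad\text{and}\qquad \log L_i^n=o(n^{1/4}).$$
*Then*
$$\Big(\mathcal S_n^\circ,\ \frac{\mathrm d_{\rm hyp}}{c_\nu n^{1/4}},\ \mu_n^\circ\Big)\xrightarrow[n\to\infty]{(d)}\mathbf S^{[g]}_{\boldsymbol\ell}$$
*for the Gromov–Hausdorff–Prokhorov topology, jointly with the convergence of the prescribed boundaries to those of the limit. The same convergence holds for $\mathcal S_n$ with $\mu_n$ in the Gromov–Prokhorov topology.*

The second assumption only excludes boundaries so short that their collars are macroscopic. For $\nu=\delta_0$ one finds $R=(c_0/2\pi)^2$, $c_\nu=2\pi/\sqrt{3c_0}$ and $\ell_i=\lim L_i^n/(2\pi\sqrt n)$. Taking also $g=b=0$ gives [BC, Theorem 2]. Section 9 lists what Theorem 1 does not cover.

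**When Penner meets Chapuy, Marcus and Schaeffer.** Part I encodes a surface by a labeled one-face map, using the Delaunay decomposition seen from the origin [BE, EP]. In genus $0$ this is the bijection of [BC, BMZ]. We use logarithms of lambda-lengths in place of angles. The $2g$ constraints then just say that label increments sum to zero around cycles. For once-punctured surfaces, the simplicity of the volume form in these coordinates goes back to Penner [Pen].

Part II splits the map into a core and side trees, as in [CMS, Bet]. The constraints are handled by a local limit theorem, and degenerate cores by an $L^2$ estimate. In the spirit of Aldous [Ald], we then add more and more marked points to the core, so no invariance principle for labeled trees is needed as input.

Part III returns to distances. It follows the strategy of [BC] and ends with Le Gall's rerooting argument [LG], which needs a small surgery when the origin is the only cusp.

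### Index of notation

| Symbol | Meaning |
|---|---|
| $y_e,\ \varphi$ | label of an arc, angle of a side of a cell |
| $K,\ u_j,\ v_j$ | number of sides and coordinates of a crown |
| $F,\ H,\ w$ | tree partition function, its derivative, width of a type |
| $\mathsf W,\ M$ | total width and minimal size of a core |
| $\mathsf C_m^{\theta,\theta'}$ | measure on chains with $m$ links |
| $\mathcal G_k,\ \mathcal Y_k$ | continuum core with $k$ marks and its labels |

The positive constants $c,C$ may change from line to line.

# Part I. Encoding by one-face maps

## 2. Bowditch–Epstein–Penner in any genus

**Horoballs.** Identify $\mathsf z=\xi+i\eta\in\mathbb H$ with the quadratic form $Q_{\mathsf z}(\mathsf a,\mathsf b)=|\mathsf a-\mathsf b\mathsf z|^2/\eta$. A nonzero vector $P=(\mathsf a,\mathsf b)$, up to sign, describes the horoball $\{\mathsf z: Q_{\mathsf z}(P)\le1\}$ centered at $\mathsf a/\mathsf b$. The signed distance from $\mathsf z$ to this horoball is $\log Q_{\mathsf z}(P)$. Two horoballs are at signed distance $2\log|\det(P,P')|$.

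Let $X$ be a surface with an origin cusp. Attach funnels to its geodesic boundaries, which does not change distances within $X$. Let $\Lambda\subset\mathbb R^2$ describe the lifts of the origin horoball with boundary length $1$. These lifts have disjoint interiors, so $\Lambda$ is closed and discrete. The signed distance to the origin horocycle is $\mathsf h(\mathsf z)=\min_{P\in\Lambda}\log Q_{\mathsf z}(P)$.

An **arc** is a simple geodesic with both ends at the origin. If a lift of an arc $e$ joins $P$ to $P'$, its lambda-length is $\lambda_e=|\det(P,P')|$ and its **label** is $y_e=\log\lambda_e$. Its **midpoint** lies at distance $y_e$ from both horoballs.

**Crowns.** A crown is an annulus bounded by a boundary geodesic of length $L$ and by $K\ge1$ arcs. For $L=0$ we only allow $K=1$, that is, a punctured monogon.

For $L>0$, lift the boundary to the imaginary axis, with the crown on its right. The corners lift to vectors $P_j=(\mathsf a_j,\mathsf b_j)$, $j\in\mathbb Z$, in the positive quadrant, with $\mathsf a_j/\mathsf b_j$ increasing and $P_{j+K}=(e^{L/2}\mathsf a_j,e^{-L/2}\mathsf b_j)$. Let $y_j$ be the label of the side $P_jP_{j+1}$ and put $v_j=\log(\mathsf b_j/\mathsf b_{j+1})$.

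If all $v_j$ are positive, the line $P_jP_{j+1}$ meets the axis $\mathsf b=0$ at $A_j=\lambda_j/(\mathsf b_j-\mathsf b_{j+1})$. We put $u_j=\log(A_j/A_{j-1})$. With $\psi(v)=\log(1-e^{-v})$,
$$y_j-y_{j-1}=u_j-v_{j-1}+\psi(v_j)-\psi(v_{j-1}),\qquad \sum_{j=1}^Ku_j=\sum_{j=1}^Kv_j=\frac L2. \tag{1}$$
The crown is **convex** if all $u_j$ and $v_j$ are positive. The broken line $(P_j)$ is then convex. Monogons count as convex.

**Allowed decompositions.** Consider finitely many disjoint arcs cutting $X$ into **cells**, each an ideal triangle or a crown. The dual graph is a map of genus $g$ with one face, which contains the origin. The decomposition is **allowed** if:

- every crown is convex;
- the lambda-lengths of every triangle are the side lengths of a nondegenerate Euclidean triangle;
- $\varphi+\varphi'<\pi$ for the angles on the two sides of every arc.

Here the **angle** of a side of a triangle is the opposite Euclidean angle, and sides of crowns have angle $0$. These conditions are invariant under a common shift of the labels.

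**Theorem 2 (Encoding).** *Almost every $X\in\mathcal M_{g,1+N}(0,\mathbf L)$ has a unique allowed decomposition. For $N>2g+2$, the push-forward of $\mathrm{WP}$ is, up to a constant depending only on $(g,N)$,*
$$\sum_{\text{one-face maps}}\mathbf 1_{\rm allowed}\prod_{e\ne e_0}\mathrm dy_e\prod_{\text{crowns}}\mathrm dv_1\cdots\mathrm dv_{K-1},$$
*where labels are shifted so that an arbitrary edge $e_0$ has label $0$.*

*Proof.* **Existence.** Call $P,P'\in\Lambda$ a Delaunay pair if they are not proportional and some positive definite form equals $1$ at $\pm P,\pm P'$ and exceeds $1$ on the rest of $\Lambda$. Any edge of the Voronoi tessellation defined by $\mathsf h$ provides such a pair. The geodesics of two such pairs cannot cross, since the difference of their forms would change sign four times on the projective line. They therefore project to finitely many disjoint arcs.

The forms equal to $1$ at $P$ and $P'$ are
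$$Q^t(\alpha P+\beta P')=\alpha^2+\beta^2+2t\alpha\beta .$$
Fix a side of the geodesic of a Delaunay pair, and choose signs so that it corresponds to the cone $\alpha,\beta>0$. Decrease $t$ from an admissible value. If a new point of $\Lambda$ reaches level $1$ at some $t>-1$, the points at level $1$ span an ideal polygon on that side.

Otherwise $|\alpha-\beta|\ge1$ on $\Lambda$. Then $\mathsf h\to\infty$ along the ray given by the normalized forms $Q^t$ as $t\downarrow-1$. So this ray ends in a funnel or in a cusp other than the origin.

- For a funnel, use the crown coordinates above. One of the lines $\alpha-\beta=\pm1$ supports the convex hull of the part of $\Lambda$ in the positive quadrant. The boundary of this hull is a periodic broken line. The points of $\Lambda$ on it are the corners of a crown with $v_j>0$ and $u_j\ge0$.
- For a cusp, the line $\alpha-\beta=1$ is invariant under the unipotent stabilizer. The points of $\Lambda$ on it are the corners of a punctured polygon.

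In each case the sides of the cell are Delaunay pairs, as one sees by perturbing the form, and its diagonals are not. By connectedness these cells tile $X$.

A polygon with four or more sides, a punctured polygon with two or more sides, or an equality $u_j=0$ imposes a nontrivial analytic equation on the lambda-lengths of a triangulation refining the cells. There are countably many such equations, so these cases form a null set.

Attach a form to each side of each cell. For a triangle, take the form equal to $1$ at its three corners. For a crown, take the square of the linear form equal to $1$ at both ends of the side. By the law of cosines, the two forms attached to an arc are $Q^{-\cos\varphi'}$ for the cell in the cone $\alpha,\beta>0$, and $Q^{\cos\varphi}$ for the other cell. The admissible values of $t$ lie strictly between these two, so $\varphi+\varphi'<\pi$. The decomposition is thus allowed.

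**Uniqueness.** Take an arc of an allowed decomposition and $t\in(-\cos\varphi',\cos\varphi)$. For any other point $P''\in\Lambda$, follow the lifted cells from this arc until one has $P''$ as a corner. The value at $P''$ of the current form strictly decreases whenever we cross an arc. By convexity, it does not increase when we pass from the entrance side to the exit side of a crown. It is at least $1$ at the end.

Hence $Q^t(P'')>1$, and every arc is Delaunay. Diagonals of convex crowns are not Delaunay, so the decomposition is the one built above.

**The measure.** Complete a decomposition into an ideal triangulation by adding, in each crown, one arc from each corner that spirals onto the boundary or ends at the cusp. In a crown with $L>0$ the new lambda-lengths are $\mathsf b_1,\dots,\mathsf b_K$.

We use three standard facts about such triangulations at fixed $\mathbf L$; see [Fock, FT] and [BMZ, §3.1].

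1. The logarithms of the lambda-lengths are global coordinates on Teichmüller space together with a choice of $N+1$ horocycles. Changing the horocycles acts by translations.
2. Shear coordinates are affine functions of these logarithms, with linear part independent of $\mathbf L$. The Weil–Petersson form has constant coefficients in shear coordinates, also independent of $\mathbf L$.
3. A flip changes one coordinate by Ptolemy's relation, so that $\log\lambda'=-\log\lambda+f(\text{other coordinates})$.

By the first two facts, $\mathrm{WP}$ is a constant multiple of Lebesgue measure modulo the translations. By the third fact and connectedness under flips [Hat], the constant does not depend on the triangulation. Fixing one new lambda-length per crown, and then $y_{e_0}$, gives the stated measure. Finally, there are no automorphisms, since they would fix more than $2g+2$ points. ∎

## 3. Enumeration of trees

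When one label of a triangle is fixed, Lebesgue measure on the other two labels equals Lebesgue measure on its angles [BC, proof of Theorem 3]. By (1), when one label of a crown is fixed, its measure is $\mathrm du\,\mathrm dv$ on a product of two simplices, as in [BMZ]. Its mass is $(L/2)^{2K-2}/(K-1)!^2$.

A **tree of type $\theta$** is an allowed planar tree of cells, planted on an arc that has label $0$ and angle $\theta$ on its outer side. Its **size** $N$ is its number of crowns. Give each crown the weight $x\,\nu(\mathrm dL)$. The total weight $F_x(\theta)$ satisfies
$$F_x(\theta)=x\,\Theta(F_x(0))+\iint_{\theta<\alpha+\beta<\pi}F_x(\alpha)F_x(\beta)\,\mathrm d\alpha\,\mathrm d\beta ,$$
where angles are always positive. By [BC, Theorem 5], $G_\theta=G_\pi+\iint_{\theta<\alpha+\beta<\pi} G_\alpha G_\beta$. Hence $F_x(\theta)=G_\theta(z(x))$, where $z(x)$ solves $xe^{\Psi(z)}=1$.

The product formula for $J_1$ shows that $ze^{\Psi(z)}$ has positive Taylor coefficients. Moreover $\Psi'(0+)=-\infty$ and $\Psi'((c_0/2\pi)^2)\ge0$. So $R$ exists, is unique, and satisfies $\Psi''(R)>0$. With $x_c=e^{-\Psi(R)}$, singular inversion [FS, Theorem VI.6] gives, for $|s|<1$,
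$$z(x_cs)=R-\zeta\sqrt{2(1-s)}+O(|1-s|),\qquad |z'(x_cs)|\le C|1-s|^{-1/2}.$$

From now on $x=x_c$. Put
$$F(\theta)=G_\theta(R),\qquad H(\theta)=G_\theta'(R)=J_0(2\theta\sqrt R),\qquad w(\theta)=\zeta H(\theta)/F(\theta).$$
Then $F\asymp1$ and $H(\theta)\asymp H(\pi)+\pi-\theta$. Also $H(\pi)=x_c\Theta'(R)$, which vanishes only if $\nu=\delta_0$. Let $\mathbb P_\theta$ be the normalized law of a tree of type $\theta$. It is $\mathbb P_0$ conditioned on the root angle, so $\mathbb P_\theta\le C\,\mathbb P_0$.

We call $w(\theta)$ the **width** of the type $\theta$. For $W>0$, let
$$q_W(t)=W(2\pi t^3)^{-1/2}e^{-W^2/2t}\,\mathbf 1_{t>0}.$$

**Lemma 3 (Sizes).** *Take at most $M$ independent trees, with types of total width $\mathsf W$ and sizes $N_j$. Put $\mathcal N=M+\sum_j(N_j-1)$.*

*(a) We have $\mathbb P(\mathcal N=n)\le Cn^{-1}(1+M^2/n)\,e^{-c\mathsf W/\sqrt n}$.*

*(b) If $M=O(\sqrt n)$ and $\mathsf W/\sqrt n\to W>0$, then $n\,\mathbb P(\mathcal N=j)-q_W(j/n)\to0$ uniformly in $j$.*

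*Proof.* With $\Xi_\theta=G_\theta e^\Psi$, we have $f_\theta(s):=\mathbb E_\theta[s^{N-1}]=\Xi_\theta(z(x_cs))/\Xi_\theta(R)$. The first two derivatives of $\Xi_\theta$ are $O(H(\theta))$ on $|z|\le R$. For $\nu=\delta_0$ this is because $\Xi_\pi\equiv1$. Also $\Xi_\theta'(R)/\Xi_\theta(R)=H(\theta)/F(\theta)$. Hence, uniformly in $\theta$,
$$f_\theta(s)=1-w(\theta)\big(\sqrt{2(1-s)}+O(|1-s|)\big),$$
$$|f_\theta'(s)|\le\frac{Cw(\theta)}{\sqrt{|1-s|}},\qquad |f_\theta(s)|\le e^{-cw(\theta)\sqrt{|1-s|}}.$$
For the last bound away from $s=1$, use $\mathbb P_\theta(N=1)\ge c$ and $\mathbb P_\theta(N=2)\ge cw(\theta)$.

Let $f$ be the product of these functions over the trees. Fourier inversion and dominated convergence give (b). For $M\le n/2$, Cauchy's formula for $f'$ on $|s|=e^{-1/n}$ gives
$$(n-M)\,\mathbb P(\mathcal N=n)\le C\int \mathsf W\,|1-s|^{-1/2}e^{-c\mathsf W\sqrt{|1-s|}}\,|\mathrm ds|\le Ce^{-c'\mathsf W/\sqrt n}.$$
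For $M>n/2$, use $\mathbb P(\mathcal N=n)\le e\,f(e^{-1/n})$. ∎

# Part II. Limits of random labeled maps

## 4. Labels along chains

A **link** is a triangle or an ordinary crown with an entrance side and a distinct exit side. Its other sides are **free**. Here and below, a free side of angle $\theta$ gets the weight $F(\theta)$ and the width $w(\theta)$.

A **chain** is a sequence of links glued exit to entrance. Let $\mathsf C_m^{\theta,\theta'}$ be the measure on allowed chains of $m\ge0$ links, with outer angles $\theta$ and $\theta'$ at the two ends and first label $0$. Write $S$ for the last label, $Y$ for the largest absolute value of a label, and $\mathsf W$ for the total width. Reversing a chain exchanges $\theta$ and $\theta'$.

Let $p_l$ be the centered Gaussian density of variance $l$. Define
$$w_3=(H*H*H)(\pi)+\tfrac12x_c\Theta''(R)=-\tfrac12(G_\pi-x_c\Theta)''(R),$$
where $*$ is convolution on $[0,\infty)$. The second equality follows from the Laplace transform of $J_0$. Thus $w_3$ is the total weight of a cell with three distinguished sides in cyclic order, each weighted by $H$ of its angle.

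**Proposition 4 (Chains).** *There is $\kappa>0$ such that the following holds with $\bar w=\zeta w_3/\kappa$.*

*(a) The mass of $\mathsf C_m^{\theta,\theta'}$ is at most $C$, and for $m\ge3$ the density of $S$ is at most $Cm^{-1/2}$. For $\eta\in[0,1]$, $y\in\mathbb R$ and $r\ge1$,*
$$\mathsf C^{0,0}_m[e^{-\eta\mathsf W}]\le Ce^{-c\eta m},\qquad \mathsf C_m^{0,0}[Y^r]\le C_r\,m^{r/2},$$
$$\mathsf C_m^{0,0}\big[e^{-\eta\mathsf W};\,S\in[y,y+1]\big]\le C(1+m)^{-1/2}e^{-c\eta m}.$$

*(b) Fix $\theta,\theta'<\pi$, let $\bar wm/\sqrt n\to l>0$, and divide labels by $c_\nu n^{1/4}$. The total mass tends to $H(\theta)H(\theta')/\kappa$, and the density of $S$ tends uniformly to this number times $p_l$. Given $S=y_n\to y$, the labels converge to a Brownian bridge of duration $l$ from $0$ to $y$. Moreover $\mathsf W/\sqrt n\to2l$, and the largest oscillation of the labels within a link tends to $0$.*

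*Proof.* We use the spectral method [HH]. On bounded Borel functions on $[0,\pi]$, let
$$\mathcal K_sf(\theta)=2\iint_{\theta<\alpha+\beta<\pi}F(\beta)\Big(\frac{\sin\alpha}{\sin(\alpha+\beta)}\Big)^sf(\alpha)\,\mathrm d\alpha\,\mathrm d\beta+\chi(s)f(0),$$
where $\chi(s)$ is the integral of $e^{sS}$ over crown links. Then
$$\mathsf C_m^{\theta,\theta'}[e^{sS}]=\mathcal K_s^m\mathbf 1_{[0,\pi-\theta')}(\theta).$$
The oscillation of the labels in a link has an exponential moment. For crowns this follows from (1). So $\mathcal K_s$ is analytic in $s$ near the imaginary axis.

**The operator $\mathcal K_0$.** We have $\chi(0)=x_c\Theta'(R)=H(\pi)$. Differentiating the equation for $G_\theta$ in $z$ gives $\mathcal K_0H=H$, and hence $H'=-2F*H$. It follows that the measure $\varpi$ on $[0,\pi)$ defined by $\varpi([0,\gamma))=H(\pi-\gamma)$ for $\gamma>0$ satisfies $\varpi\mathcal K_0=\varpi$. Put $\kappa=\varpi(H)$.

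The kernel $f\mapsto\mathcal K_0(Hf)/H$ defines a Markov chain of exit angles and links. For $\nu=\delta_0$ it is the spine chain of [BC]. It satisfies Doeblin's condition. Indeed, if $H(\pi)>0$ it jumps to $0$ with probability at least $H(\pi)$, and otherwise its transition density is bounded below on $[0,\pi/2]$. Since $\mathcal K_01\le CH$, we get $\mathcal K_0^mf\to H\,\varpi(f)/\kappa$ geometrically fast in operator norm.

A stationary link has its original weight times $H(\varphi_{\rm in})H(\varphi_{\rm out})/\kappa$. This law is invariant under reversal, so the mean label increment is $0$. Choosing a free side on the left or on the right, and using $wF=\zeta H$, shows that the mean width is $2\zeta w_3/\kappa=2\bar w$.

**The operators $\mathcal K_{it}$.** These are compact by the Arzelà–Ascoli theorem. Suppose that $t\ne0$ and that $f$ is an eigenfunction whose eigenvalue has modulus at least $1$. Then $|f|\le\mathcal K_0|f|$, and integrating against $\varpi$ forces equality. This is impossible because $\sin^{-it}(\alpha+\beta)$ is not constant in $\beta$. So the spectral radius is less than $1$, locally uniformly in $t\ne0$.

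For large $t$ we have $\|\mathcal K_{it}\|\le C|t|^{-1/2}$. For the first term, apply van der Corput's lemma in $\beta$, using $|(\log\sin)''|\ge1$. For the second, $\chi(it)=O(1/|t|)$: given $v$, the increment is a translate of a partial sum of the $u_j$, whose density has bounded variation, summably in $K$.

Near $t=0$ the leading eigenvalue is $1-\sigma^2t^2/2+O(|t|^3)$. Therefore
$$\Big(\sum_m\mathcal K_{it}^m1(0)\Big)^{-1}=\tfrac12\kappa\sigma^2t^2+o(t^2).$$

**The variance.** In genus $0$, the label of a monogon is the distance between the unit horocycles of its cusp and of the origin. The cells between two monogons form a chain carrying trees. So, with $x$ in place of $x_c$, the sum $\sum_m\mathcal K_s^m1(0)$ is the distance-dependent three-point function of [BMZ, Theorem 5], at $u=s/2$ and $\mu=x\nu/2$. That theorem states that it equals
$$\frac{\sin\pi s}{\pi s}\Big/\sum_{j\ge0}\frac{(s^2/2)^j}{(2j+1)!!}\,(G_\pi-x\Theta)^{(j+1)}(z(x)).$$
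For $s=it$ both sides are analytic in $|x|<x_c$. For $t\ne0$ we may let $x\uparrow x_c$, by the bound on the spectral radius. The term $j=0$ then vanishes and the term $j=1$ is $w_3t^2/3$. Hence
$$\sigma^2=\frac{2w_3}{3\kappa}=c_\nu^2\,\bar w .$$

**Conclusion.** Fourier inversion now gives the density statements in (a) and (b). Since $\mathcal K_01\le CH$, all links but the last have a bounded density with respect to the Markov chain.

Under that chain, each link has width at least $c$ with conditional probability at least $c$. This gives the bound on $e^{-\eta\mathsf W}$. Applying it to the first half of the chain, and the density bound to the second half, gives the joint bound. The bound on $Y$ is the usual maximal moment inequality for centered additive functionals of Doeblin chains.

Finally, condition on $S=y_n$. The first $\lfloor3m/4\rfloor$ links have a bounded density with respect to the Markov chain, and this density is asymptotic to the ratio of Gaussian densities that defines the Brownian bridge. The functional central limit theorem, the law of large numbers and a union bound give (b) on this part. Reversal gives it on the last three quarters. ∎

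## 5. Scaling limit of the cores

### 5.1. Large crowns

Let $\Gamma_{L,d}$ be the measure on crowns of length $L$ with $d\ge1$ distinguished sides, called **legs**, in cyclic order. The first leg has label $0$ and the other $K-d$ sides are free. The mass of $\Gamma_{L,d}$ is
$$\frac{\partial_R^{d-1}I_0(L\sqrt R)}{(d-1)!}=\frac{1}{(d-1)!}\Big(\frac L{2\sqrt R}\Big)^{d-1}I_{d-1}(L\sqrt R). \tag{2}$$
We view the density $\gamma$ of the labels of the legs as a shift-invariant function on $\mathbb R^d$.

**Lemma 5 (Crowns).** *(a) We have*
$$\sum_{\mathbf p\in\mathbb Z^d,\ p_1=0}\ \sup_{\mathbf p+[0,1)^d}\gamma\ \le\ C_d(1+L)^{d-1}I_0(L\sqrt R).$$

*(b) Let $L=L_i^n$, with $\ell_i>0$ or $d=1$. The mass (2), divided by $I_0(L\sqrt R)$, is asymptotic to $(\ell_i\sqrt n/\zeta)^{d-1}/(d-1)!$. Under the normalized measure, the width divided by $\sqrt n$ tends to $\ell_i$, and the legs are asymptotically uniformly placed. The labels divided by $c_\nu n^{1/4}$ converge to $\sqrt3$ times an independent Brownian bridge of duration $\ell_i$. Finally, $\max_j(v_j-\psi(v_j))=o_{\mathbb P}(n^{1/4})$.*

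*Proof.* (a) Fix $K$, $v$ and the positions of the legs. By (1), the increments between consecutive legs are translates of block sums $U_1,\dots,U_d$ of the $u_j$, with block sizes $K_r\ge1$. These sums have density $\prod_rU_r^{K_r-1}/(K_r-1)!$ on $\{\sum U_r=L/2\}$, which is nondecreasing in each variable.

Its supremum over one of our cubes is therefore at most its integral over a shifted unit cube in $\{\sum U_r=L/2+3d\}$. The shifted cubes can be taken disjoint. So the sum in (a) is at most the mass of $\Gamma_{L+6d,d}$, and (2) gives the bound.

(b) The variable $K$ has weights $\binom{K-1}{d-1}(L\sqrt R/2)^{2K-2}/(K-1)!^2$. It is tight if $L$ is bounded, and $K\sim L\sqrt R/2$ in probability if $L\to\infty$. Also $w(0)=\zeta/R$, which gives the width.

Given $K$, the legs are uniform, and $u$ and $v$ are independent normalized sequences of exponential variables. Thus $\max v_j=O_{\mathbb P}(\log n)$ and $\max|\log(v_j/L)|=O_{\mathbb P}(\log n)$. By (1) and Donsker's theorem, for $L\to\infty$ the labels form asymptotically a bridge with variance parameter
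$$2K\Big(\frac L{2K}\Big)^2\sim\frac L{\sqrt R}=\big(3\ell_i\,c_\nu^2+o(1)\big)\sqrt n .$$
For bounded $L$ the labels are tight. ∎

### 5.2. Continuum cores

Fix $k\ge2$. A **scheme** is a one-face map of genus $g$ with $b+k$ labeled **special** vertices, the last $k$ of which are the **marks**. Its other vertices, the **nodes**, have degree at least $3$. There are finitely many schemes. A scheme is **dominant** if all nodes have degree $3$, and if the marks and the vertices $i\le b$ with $\ell_i=0$ are leaves.

From a dominant scheme we build a metric graph $\mathcal G_k$. Each edge $e$ gets a length $l_e$. Each vertex $i$ with $\ell_i>0$ becomes a circle of length $\ell_i$, to which its edges are attached in cyclic order. The face has perimeter $W_k=2\sum_el_e+\sum_i\ell_i$.

The graph carries a continuous function $\mathcal Y_k$ that vanishes at the first mark. On each circle it is an additive constant plus $\sqrt3$ times a Brownian bridge. Along each edge it interpolates its end values by a Brownian bridge. The law of $(\mathcal G_k,\mathcal Y_k)$ has density proportional to
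$$q_{W_k}(1)\prod_ep_{l_e}(\Delta_e\mathcal Y_k), \tag{3}$$
where $\Delta_e$ is the increment along $e$. The reference measure is the product of:

- counting measure on dominant schemes;
- the laws of the bridges;
- Lebesgue measure on the $l_e$, on the spacings of the edges around the circles, on the additive constants, and on the values at the remaining vertices.

### 5.3. Convergence

List the ordinary boundaries of $\mathcal S_n$ in uniform random order as $\mathfrak p_1,\mathfrak p_2,\dots$. Declare the prescribed crowns and the crowns of $\mathfrak p_1,\dots,\mathfrak p_k$ special. In the map of Theorem 2, repeatedly erase non-special leaves.

What remains is the **$k$-core**, a scheme whose edges are replaced by chains. Each free side of the core carries a **side tree**. We root the scheme at a leg of the first mark, with weight one over its number of legs.

To rescale the core, give length $\bar w/\sqrt n$ to each link and length $w(0)/\sqrt n$ to each side of a prescribed crown. Divide labels by $c_\nu n^{1/4}$.

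**Proposition 6 (Cores).** *The rescaled $k$-core converges in law to $(\mathcal G_k,\mathcal Y_k)$: the scheme and the lengths converge, and the labels converge uniformly. Its total width divided by $\sqrt n$ converges jointly to $W_k$. The labels oscillate by $o_{\mathbb P}(n^{1/4})$ on each cell other than the prescribed crowns, uniformly over these cells, and the last estimate of Lemma 5(b) holds. The crowns of the marks converge jointly to independent samples of $\Theta(R)^{-1}\int\Gamma_{L,1}\,\nu(\mathrm dL)$, independent of $(\mathcal G_k,\mathcal Y_k)$.*

*Proof.* Weight the cells of the core as in Sections 4 and 5.1, and divide the weight of the $i$th prescribed crown by $I_0(L_i^n\sqrt R)$. Let $\mathsf W$ be the total width. Let $M$ be the number of free sides plus the number of non-special crowns of the core.

By Theorem 2, the law of the core is proportional to its weight times $\mathbb P(\mathcal N=n-k)$, in the notation of Lemma 3. Given the core, the side trees are independent with laws $\mathbb P_\theta$, conditioned on $\mathcal N=n-k$.

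Let $\mathbf m=(m_e)$ be the numbers of links in the chains and $|\mathbf m|$ their sum. Every free side of a crown has width $w(0)$, so
$$M\le|\mathbf m|+C\mathsf W+C. \tag{4}$$
Write $d_i$ for the degrees of the special vertices. By Euler's formula, the number of edges of a scheme is
$$E=E_0-\sum_{\rm special}(d_i-1)-\sum_{\rm nodes}(\deg-3),\qquad E_0=6g+2(b+k)-3 .$$

**Step 1: an upper bound.** Fix a scheme and a spanning tree $\mathsf T$ of it. There are $2g$ edges outside $\mathsf T$. We claim that the total contribution of the cores with given $\mathbf m$ is at most
$$\frac Cn\,\prod_{i\le b}(1+L_i^n)^{d_i-1}\;e^{-c|\mathbf m|/\sqrt n}\prod_{e\notin\mathsf T}(1+m_e)^{-1/2}. \tag{5}$$

Drop the angle conditions at both ends of each chain. By Lemma 3(a) and (4), the probability factor is at most $Cn^{-1}(1+|\mathbf m|^2/n)e^{-c\mathsf W/\sqrt n}$. Let $\mathsf k_e$ be the image under $S$ of the measure $e^{-c\mathsf W/\sqrt n}\,\mathsf C^{0,0}_{m_e}$.

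What remains is an integral over the labels of the half-edges of the scheme, with the root label ranging over $[0,1)$. Each edge acts by convolution with $\mathsf k_e$. Each crown contributes its density $\gamma$. Each triangle contributes the indicator $T$ of the triangle inequalities.

Split $T=\sum T_{p,r}$, where $p$ is the integer part of the largest label and $r$ is the integer part of the difference between the largest and the smallest. The triangle inequality forces the middle label to lie within $Ce^{-r}$ of the largest. So $\|T_{p,r}\|_2\le Ce^{-r/2}$, and $T_{p,r}$ is supported in a cube of side $r+2$.

Bound each $\gamma$ by a sum of multiples of indicators of unit cubes, using Lemma 5(a). Regard each such indicator as a product of functions of one variable. Every edge now joins two different factors, because a loop at a trivalent vertex would bound a face.

Repeated use of the Cauchy–Schwarz inequality, as in [Fin], bounds each term by the product of the $L^2$ norms of the factors and the operator norms of the edges. Convolution with $\mathsf k_e$ from $L^2(I)$ to $L^2(I')$ has norm at most $\mathsf k_e(I'-I)$.

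For $e\notin\mathsf T$, bound this by the joint estimate of Proposition 4(a). Then sum over the positions of the vertices, from the leaves of $\mathsf T$ to its root. Each $e\in\mathsf T$ contributes $\mathsf k_e(\mathbb R)\le Ce^{-cm_e/\sqrt n}$. Both operations lose a factor polynomial in the $r$'s, which the factors $e^{-r/2}$ absorb. This proves (5).

Put $\beta=(E_0-g)/2-1$. The sum of (5) over $\mathbf m$ is $O(n^\beta)$, and it is $o(n^\beta)$ if the scheme is not dominant. The part of the sum in which some $m_e/\sqrt n$ lies outside $[\epsilon,1/\epsilon]$ is $O(\sqrt\epsilon\,n^\beta)$.

**Step 2: the main term.** Take a dominant scheme, with all $m_e/\sqrt n\in[\epsilon,1/\epsilon]$. Integrate over the cells at the vertices and over the chains of $\mathsf T$, which determines all the labels at the vertices. The other $2g$ chains then contribute densities bounded by $Cn^{-1/4}$.

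By Proposition 4, Lemma 5 and Lemma 3(b), dominated convergence applies. It yields the measure (3), together with the other assertions of the proposition, multiplied by the following factors:

- $w_3$ for each node, after collecting the factors $H$ of its three chains;
- $\sqrt n/(\kappa\bar w)=\sqrt n/(\zeta w_3)$ for each edge, after passing from $m_e$ to $l_e$;
- $(\sqrt n/\zeta)^{d_i-1}$ for each prescribed crown;
- $\Theta(R)^k(c_\nu n^{1/4})^{-2g}n^{-1}$.

Let $D=\sum(d_i-1)$. The scheme has $E_0-D$ edges and $4g-2+b+k-D$ nodes. So the powers of $D$ cancel, and the product is the same constant times $n^\beta$ for every dominant scheme. Letting $\epsilon\to0$ and using Step 1 completes the proof. ∎

## 6. The side trees

For a planted tree with root label $0$, let $\mathrm{osc}$ be the largest absolute value of its labels.

**Lemma 7.** *For all large $r$, we have $\mathbb E_0[\mathrm{osc}^r;\,N=j]\le C_r\,j^{r/4-3/2}$ for every $j\ge1$.*

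*Proof.* Put $A_0=0$ and $A_j=\max_{i\le j}i^{3/2-r/4}\,\mathbb E_0[\mathrm{osc}^r;N=i]$. Let $\|\cdot\|$ be the $L^r$ norm for the measure on trees of size $j$ with a distinguished crown. Thus $\|\mathrm{osc}\|^r=j\,\mathbb E_0[\mathrm{osc}^r;N=j]$.

Such a tree consists of a chain with measure $\mathsf C_m^{0,0}$, a final crown with one leg, and side trees $\tau_a$. Include the final crown in $Y$, $M$ and $\mathsf W$. Then $\mathrm{osc}\le Y+\max_a\mathrm{osc}(\tau_a)$.

By Lemma 3(a), (4), Proposition 4(a) and the Cauchy–Schwarz inequality,
$$\|Y\|^r\le C_r\,j^{-1}\sum_m(1+m)^{r/2}e^{-cm/\sqrt j}\le C_r'\,j^{r/4-1/2}.$$

Let $\mathcal N'$ be the size after removing one side tree. The same estimates show that $\sum_m\mathsf C_m^{0,0}[M\,\mathbb P(\mathcal N'=j')]\le C$ for every $j'\ge1$, whichever tree is removed. Since $\mathbb P_\theta\le C\,\mathbb P_0$, for $r\ge6$ we get
$$\big\|\max_a\mathrm{osc}(\tau_a)\big\|^r\le C\sum_{i<j}\mathbb E_0[\mathrm{osc}^r;N=i]\le\frac{C\,A_{j-1}}{r/4-1/2}\,j^{r/4-1/2},$$
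with $C$ independent of $r$. For $r$ large, Minkowski's inequality gives $A_j^{1/r}\le C_r''+\vartheta A_{j-1}^{1/r}$ with $\vartheta<1$. So $(A_j)$ is bounded. ∎

We now construct all the continuum cores together. Given $(\mathcal G_2,\mathcal Y_2)$, let $B$ be a standard Brownian first passage bridge from $0$ to $-W_2$ of duration $1$, with running minimum $\underline B$. Graft the real trees coded by the excursions of $B-\underline B$ along the face of $\mathcal G_2$, at distance $-\underline B$ from the first mark. Extend the labels to these trees by Brownian motion.

The result is the **continuum map**, whose contour is parametrized by $[0,1]$. Let $Z_t$ be the label at time $t$, which is continuous in $t$. Write $s\sim t$ if the times $s$ and $t$ visit the same point.

Let $U_1=0$ and $U_2$ be the times of the two marks, and let $U_3,U_4,\dots$ be independent uniform times. By Bismut's decomposition, adding the branch to a uniform time attaches an edge of Lebesgue-distributed length at a Lebesgue-distributed position on the face. So the subgraph spanned by $\mathcal G_2$ and $U_3,\dots,U_k$ has the law (3). We take it as $(\mathcal G_k,\mathcal Y_k)$. Since the trees have infinite total length, $W_k\to\infty$ almost surely.

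**Proposition 8 (Side trees are small).** *For every $\epsilon>0$,*
$$\lim_{k\to\infty}\limsup_{n\to\infty}\mathbb P\big(\text{some side tree of the $k$-core has }\mathrm{osc}>\epsilon n^{1/4}\big)=0 .$$

*Proof.* Fix $r>6$ as in Lemma 7 and condition on the core. By Skorokhod's theorem we may assume that it converges, with $W=W_k$. When $W\ge1$, (4) gives $M\le CW\sqrt n$ for large $n$. Lemmas 7 and 3(b) then give
$$\limsup_n\,n^{-r/4}\,\mathbb E\Big[\sum_a\mathrm{osc}(\tau_a)^r\,\Big|\,\text{core}\Big]\le CW\int_0^1t^{r/4-3/2}\,\frac{q_W(1-t)}{q_W(1)}\,\mathrm dt .$$
After the substitution $u=t/(1-t)$, the right side is at most
$$CW\int_0^\infty u^{r/4-3/2}e^{-W^2u/2}\,\mathrm du=C'W^{2-r/2}.$$
Conclude with Markov's inequality and $W_k\to\infty$. ∎

# Part III. Convergence to the Brownian surfaces

## 7. Distances from labels

Let $X$ have an allowed decomposition, with labels normalized by the unit horocycle at the origin. List the ends of the arcs in cyclic order around the origin. This is the contour of the one-face map. Let $y_i$ and $x_i$ be the label and the midpoint of the arc of the $i$th end.

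Let $\rho\ge1$ be an upper bound for the logarithm of the number of ends, for all $|y_{i+1}-y_i|$, and for all $v_j-\psi(v_j)$ in crowns with $L>0$.

**Lemma 9.** *With an absolute constant $C$:*

*(a) $|\mathsf h(x_i)-y_i|\le\log2$ and $0\le\min y\le C\rho$.*

*(b) $\mathrm d_{\rm hyp}(x_i,x_j)\le y_i+y_j-2\min_{[i,j]}y+C\rho$, for either cyclic interval between $i$ and $j$.*

*(c) Every point of $X^\circ$ is within $C\rho$ of a midpoint.*

*(d) Outside a set of area $C$, every point of a cell is within $C\rho$ of the midpoint of a side of that cell.*

*(e) Each boundary, or unit horocycle of a cusp other than the origin, is within Hausdorff distance $C\rho$ of the midpoints of the sides of its crown.*

*Proof.* The form of a midpoint is $\lambda_eQ^0$. We have $Q^0\ge Q^t/2\ge1/2$ on $\Lambda$ for an admissible $t$. This gives the first part of (a).

Put the origin at $\infty$, with period $1$. The ends become vertical lines, and $x_i$ has height $e^{-y_i}\le1$. The gap between consecutive lines is $\lambda''/(\lambda_i\lambda_{i+1})$, where $\lambda''$ is the lambda-length between their lower endpoints.

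In a triangle, $\lambda''\le\lambda_i+\lambda_{i+1}$. At the corner $P_j$ of a crown, $\lambda''=\lambda_{j-1}e^{-v_j}+\lambda_je^{v_{j-1}}$, with $v=0$ for a monogon. Hence
$$\text{each gap adjacent to the end } i \text{ is at most } 2e^{2\rho-y_i}. \tag{6}$$
The gaps sum to $1$, which completes (a). For (b), go up from $x_i$ to the height $2e^{3\rho}\exp(-\min_{[i,j]}y)$, move horizontally by a distance at most $1$, and go down to $x_j$.

Next we show that every point of $X^\circ$ is within $C\rho$ of a side of its cell. This is clear for triangles and monogons. In a crown with $L>0$, put $r_j=\mathsf a_j/\mathsf b_j$. The $j$th side is a half-circle of diameter $g_j=r_{j+1}-r_j=\lambda_j/(\mathsf b_j\mathsf b_{j+1})$. Since $\mathsf a_j$ increases and $r_j\ge g_{j-1}$,
$$g_j\ge e^{-\rho}\,r_{j+1},\qquad r_{j+1}/r_j\le1+g_j/g_{j-1}\le1+e^{3\rho}. \tag{7}$$
Let $\xi+i\eta$ be a point of the crown. After a horizontal move of length at most $1$, we have either crossed a side or reached a point with $\eta\le\xi$, say with $\xi\in[r_j,r_{j+1}]$. If $\eta\le g_j/2$, this point is within distance $1$ of the $j$th side. Otherwise, by (7), it is within $C\rho$ of the top of that side.

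The top of the $j$th side is at distance $v_j$ from its midpoint, so (7) also gives (e). For a monogon, (e) is immediate.

For (c), it now suffices to consider a point on an arc with $\mathsf h\ge-C\rho$. It lies above some $x_i$, at a height $e^{-y}$ with $-C\rho\le y\le y_i$. If $y\le\min_jy_j$, it is within $C\rho$ of the midpoint of minimal label, by (a). Otherwise let $j$ be the first index from $i$ on with $y_j\le y$. Then $y_j\ge y-\rho$, and by (6) the point is within $C\rho$ of $x_j$.

For (d), suppose the nearby point on a side is more than $C'\rho$ above its midpoint $x_i$, with $C'$ large. Our point is then above the height $e^{3\rho-y_i}$. By convexity of the lifted cell, it lies in one of the two vertical strips adjacent to the end $i$. By (6), these regions have total area at most $C$. The points at depth more than $\rho$ in the cusps have total area at most $C$ as well. ∎

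## 8. Proof of Theorem 1

On the continuum map, put
$$D^\circ(s,t)=Z_s+Z_t-2\max\Big(\min_{[s,t]}Z,\ \min_{[t,s]}Z\Big),$$
where intervals are cyclic. Let $D^*$ be the largest pseudo-metric on $[0,1]$ that is bounded by $D^\circ$ and vanishes on $\sim$. We use the following description of the limit, from [BM, Theorem 1.1 and Chapter 6]; the latter is Section 7 of the arXiv version. See also [Bet].

**Theorem 10 (Bettinelli–Miermont).** *The quotient of $[0,1]$ by $\{D^*=0\}$, with the metric $D^*$ and the image of Lebesgue measure, has the law of $\mathbf S^{[g]}_{\boldsymbol\ell}$. Its boundaries are the images of the circles, or of the special vertices when $\ell_i=0$. For independent uniform times $U,V$,*
$$D^*(U,V)\overset{(d)}=Z_U-\min Z. \tag{8}$$

The auxiliary marks play no role in the resulting space. Both sides of (8) are the limit law of the rescaled distance between two uniform vertices of a quadrangulation.

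### 8.1. The label process

Start the contour of $\mathcal S_n$ at the root leg of $\mathfrak p_1$. The **time** of an end is the proportion of ordinary crowns met before it. Choose a nondecreasing surjection $t\mapsto i_n(t)$ from $[0,1]$ to the ends, such that the time of $i_n(t)$ is within $2/n$ of $t$. Put
$$Z^n_t=\frac{y_{i_n(t)}-y_{i_n(0)}}{c_\nu n^{1/4}},\qquad D^n(s,t)=\frac{\mathrm d_{\rm hyp}(x_{i_n(s)},x_{i_n(t)})}{c_\nu n^{1/4}} .$$
Let $U_j^n$ be the time at which $\mathfrak p_j$ is first met.

In both the discrete and the continuum setting, the $k$-core is obtained from the $(k+1)$-core by erasing a pendant edge. So Proposition 6 gives the joint convergence of all the cores. The time $U_j^n$ is within $O_{\mathbb P}(k^{-1/2})$ of the proportion of the first $k$ marks that precede $\mathfrak p_j$. This proportion can be read on the $k$-core, and the same holds in the continuum. Hence $U_j^n\to U_j$ jointly with the cores. We use Skorokhod's theorem to make these convergences almost sure.

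The first $k$ marks cut the contour into intervals, which we call **$k$-intervals**. By Propositions 6 and 8, the values of $Z^n$ on a $k$-interval are close to values of $\mathcal Y_k$ on the corresponding part of the face. The error tends to $0$ in probability as $n\to\infty$ and then $k\to\infty$. These values of $\mathcal Y_k$ are values of $Z$ on the corresponding continuum interval. Since the $k$-intervals shrink and $Z$ is continuous,
$$\sup_t|Z^n_t-Z_t|\to0\quad\text{in probability}. \tag{9}$$

We can now take $\rho=o_{\mathbb P}(n^{1/4})$ in Lemma 9. There are $O(n)$ ends, by the Gauss–Bonnet formula. The label increments are controlled by (9), and the prescribed crowns by Proposition 6.

In an ordinary crown with $L>0$, all $v_j$ are at most $A/2$ and one of them is at least $L/2K$. By (1), $|\psi(v_j)-\psi(v_{j'})|$ is at most $L/2$ plus the oscillation of the labels on that crown. This oscillation is uniformly $o_{\mathbb P}(n^{1/4})$ by Propositions 6 and 8.

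### 8.2. The upper bound

By Lemma 9(b) and (9), $D^n\le D^\circ+o_{\mathbb P}(1)$ uniformly. With the triangle inequality, this shows that every sequence has a subsequence along which $D^n$ converges uniformly in law, jointly with all the above. The limit is a continuous pseudo-metric $\mathfrak D\le D^\circ$.

Let $s\sim t$ with $s\neq t$. For $k$ large, the common point lies on $\mathcal G_k$, and $s,t$ are two of its visits by the face. Since $\mathcal G_k$ has degree at most $3$, $k$-intervals containing $s$ and $t$ run along opposite sides of a common edge of the scheme.

For large $n$, the corresponding discrete intervals therefore contain the two ends of one arc, and these have the same midpoint. Letting $n\to\infty$ and then $k\to\infty$ gives $\mathfrak D(s,t)=0$. Hence
$$\mathfrak D\le D^*. \tag{10}$$

### 8.3. Rerooting

Fix distinct $j,j'\ge3$, and let $\mathcal E_j$ be the event that the crown of $\mathfrak p_j$ has a single side. By Proposition 6, in the limit these events are independent, have probability $1/\Theta(R)>0$, and are independent of the continuum map and of the times.

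On $\mathcal E_j$, replace this crown by a monogon. A one-sided crown has mass $1$ whatever its length. By Theorem 2, the new surface $\mathcal S_n'$ has the Weil–Petersson law with $\mathfrak p_j$ turned into a cusp.

This replacement changes distances between points outside the cell by $O(1)$. To see this, parametrize its side $e$ by the signed distance $t$ to the midpoint. In either surface, Lemma 9(a) and the Lipschitz property give $\mathsf h=y_e-|t|+O(1)$ on $e$. The points $t$ and $-t$ are at distance $O(1)$, since the gap between the two ends is $2\cosh(L/2)e^{-y_e}$. So the points $t,t'$ of $e$ are at distance $\big||t|-|t'|\big|+O(1)$ in both surfaces. It remains to modify any path between its first and last visits to $e$.

The law of $\mathcal S_n'$ is invariant under exchanging the origin and $\mathfrak p_j$. So the distances from their unit horocycles to $\mathfrak p_{j'}$ have the same law. By Lemma 9(a) and (e), in the limit and conditionally on $\mathcal E_j$,
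$$\mathfrak D(U_j,U_{j'})\overset{(d)}=Z_{U_{j'}}-\min Z\overset{(d)}=D^*(U_j,U_{j'}),$$
where the second equality is (8). With (10), this forces $\mathfrak D(U_j,U_{j'})=D^*(U_j,U_{j'})$ almost surely on $\mathcal E_j$.

The pairs $(U_j,U_{j'})$ for which $\mathcal E_j$ holds are almost surely dense in $[0,1]^2$. By continuity $\mathfrak D=D^*$. Thus $D^n\to D^*$ without passing to a subsequence.

### 8.4. Measures and boundaries

Put a point of $\mathcal S_n^\circ$ in correspondence with $t\in[0,1]$ when it lies within $C\rho$ of $x_{i_n(t)}$. By Lemma 9(c) this is a correspondence, and its rescaled distortion with respect to $D^*$ tends to $0$.

A $k$-interval contains a side of the $i$th prescribed crown exactly when the corresponding part of the face visits the $i$th special vertex of the scheme. Together with Lemma 9(e), this gives the convergence of the prescribed boundaries.

By the Gauss–Bonnet formula, a side tree of size $N$ has area $(2N-1)\pi$. The $k$-core has $O_{\mathbb P}(\sqrt n)$ sides, and hence area $O_{\mathbb P}(\sqrt n)$. So the cells met in a $k$-interval have total area $2\pi$ times the number of its ordinary crowns, up to $O_{\mathbb P}(\sqrt n)$.

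Send each point to the time of a side of its cell given by Lemma 9(d). The image of $\mu_n$ then converges to Lebesgue measure, and all but a vanishing mass is moved by at most $C\rho$. This proves the Gromov–Prokhorov convergence.

Passing to $\mathcal S_n^\circ$ removes area $1$ at the origin and from each monogon. By Proposition 6, whether a mark is a cusp is asymptotically independent of the times and of the other marks. A second moment computation shows that cusps form asymptotically the same proportion of the ordinary boundaries in every time interval. So the image of $\mu_n^\circ$ also converges to Lebesgue measure. With Theorem 10, this proves the Gromov–Hausdorff–Prokhorov convergence. ∎

## 9. A few questions

The following natural extensions of Theorem 1 are not proved here.

- Does it hold with no cusp at all? Our coordinates need the origin. In genus $0$, the bijection of [Zon] is a possible substitute.
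- Does it hold for an arbitrary bounded deterministic sequence of ordinary lengths? We treat equal lengths and lengths weighted by $\nu$.
- What is the limit when a prescribed length is much larger than $\sqrt n$?
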